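\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\numb}{\par\medskip\refstepcounter{subsubsection}\noindent{\bf\thesubsubsection}\ }
\newenvironment{stat}[1]{\numb{\bf #1.}\ \itshape}{\par\medskip}
\newenvironment{para}[1]{\numb{\bf #1.}\ }{\par\medskip}
\newenvironment{main}[1]{\par\medskip\noindent{\bf Theorem #1.}\ \itshape}{\par\medskip}
\newenvironment{proo}{\par\noindent{\bf Proof:}\ }{\hfill$\square$\par\medskip}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
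\newcommand{\ii}{\mathfrak i}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Kb}{\overline K}
\newcommand{\Kfl}{K^{\mathrm{fl}}}
\newcommand{\Kst}{K^{\mathrm{st}}}
\newcommand{\Kcr}{K^{\mathrm{cr}}}

\begin{document}

\begin{center}
{\Large\bf Fields of points of finite flat group schemes}

\bigskip
Claude. Autonomous unpublished manuscript

\bigskip\bigskip
{\bf Abstract}

\bigskip
\begin{minipage}{0.92\textwidth}\small
Let $K$ be a finite extension of $\QQ_p$ with ramification index $e$. We
prove that the points of all finite flat commutative $\cO_K$-group schemes,
taken together, do not generate the algebraic closure of $K$. This rests on
a form of Sen's theorem which is uniform in the group scheme: there is a
constant $c$, which may be taken to be $10e$ for odd $p$, such that the
Galois group $\Gamma$ of any such field of points satisfies
$\Gamma^{u+e}=(\Gamma^u)^p$ for all $u\ge c$. The same holds for semi-stable
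representations of arbitrary dimension with bounded Hodge-Tate weights. We
also show that if a $p$-adic Lie extension lies in the field generated by
these points, then its inertia Lie algebra is crystalline with weights in
$\{-1,0,1\}$, and we give an application to abelian varieties over number
fields.
\end{minipage}
\end{center}

\bigskip
\tableofcontents

\section{Introduction}

\noindent{\bf 1.1. Context.}
Let $K$ be a finite extension of $\QQ_p$, with ring of integers $\cO_K$,
absolute ramification index $e$ and absolute Galois group
$G_K=\Gal(\Kb/K)$. Finite flat group schemes are always assumed commutative
and of $p$-power order. One reason for wanting to know them, put forward by
M\'ezard, Romagny and Tossici~\cite{MRT} in their study of the models of
$\mu_{p^n}$, is that their points carry representations of $G_K$. This
article asks how much of $G_K$ can be seen in this way.

Let $\Kfl$ be the field generated over $K$ by the points of all finite flat
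$\cO_K$-group schemes. It is also the field generated by the $p$-power
torsion of all abelian varieties over $K$ with good reduction. By Lubin-Tate
theory it contains the maximal abelian extension of $K$. The equality
$\Kfl=\Kb$ would thus be a non-abelian form of the local Kronecker-Weber
theorem.

Three classical results restrict these fields of points.
Raynaud~\cite{Ra} determined the tame characters that can occur, but his
condition is empty when $e\ge p-1$. Fontaine~\cite{Fo} proved that the
ramification group $G_K^u$ acts trivially on a group scheme killed by $p^n$
as soon as $u>e(n+\frac1{p-1})-1$. Bounds for higher weights are due to
Abrashkin~\cite{Ab}, Hattori~\cite{Ha}, Caruso and Liu~\cite{CL} and
Caruso~\cite{Ca}. They grow with $n$, so by themselves they exclude no
extension from $\Kfl$. Finally Sen~\cite{Sen}, following Wyman~\cite{Wy},
compared the ramification filtration of a $p$-adic Lie extension with its
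filtration by $p^n$-th powers. His theorem applies to each $p$-divisible
group, but only beyond a threshold which depends on that group.

\bigskip
\noindent{\bf 1.2. Results.}
We show that the threshold can be chosen once and for all. For $r\ge 1$, let
$\Kst_r$ (resp.\ $\Kcr_r$) be the compositum of the fields cut out by all
semi-stable (resp.\ crystalline) representations of $G_K$, of any dimension,
with Hodge-Tate weights in $[0,r]$. We have $\Kfl=\Kcr_1$.

\begin{main}{A}
There is a constant $c=c(K,r)$ with the following property. Let $L/K$ be a
Galois extension contained in $\Kst_r$, with group $\Gamma$. Then for all
real numbers $u,w\ge c$:
\begin{enumerate}
\item[\rm(1)] $\Gamma^{u+e}=\{g^p\,;\,g\in\Gamma^u\}$,
\item[\rm(2)] $[\Gamma^u,\Gamma^w]\subset\Gamma^{u+w-c+3e}$.
\end{enumerate}
If $p$ is odd one may take $c=(8+\alpha)e$, where $\alpha\ge 0$ is any
integer such that $p^\alpha(p-1)\ge 8r$. In particular, for odd $p$ the
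value $c=10e$ works for all finite flat group schemes.
\end{main}

The second result shows that the field $\Kst_r$ remembers the bound on the
weights.

\begin{main}{B}
Let $M/K$ be a Galois extension whose group is a $p$-adic Lie group, and let
$\ii$ be the Lie algebra of its inertia subgroup, with the adjoint action of
$G_K$. If $M\subset\Kst_r$ (resp.\ $M\subset\Kcr_r$), then $\ii$ is
semi-stable (resp.\ crystalline) with Hodge-Tate weights in $[-r,r]$.
\end{main}

This is clear when $M$ lies in the field cut out by a single
representation. In that case it is the analogue of Deligne's remark on the
Hodge structures built from abelian varieties (\cite{De}, \S7). In
Theorem~B, however, the finite layers of $M$ may come from unrelated
representations of unbounded dimensions. We can now answer the question
above.

\begin{main}{C}
We have $\Kfl\ne\Kb$ for every $K$. More precisely:
\begin{enumerate}
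\item[\rm(1)] Let $L/K$ be a finite Galois extension. If it is unramified
then $L^{\rm ab}\subset\Kfl$. If it is ramified then $L^{\rm ab}$ is not
contained in any of the fields $\Kst_r$.
\item[\rm(2)] The sequences $(\Kcr_r)_{r\ge1}$ and $(\Kst_r)_{r\ge 1}$ are
strictly increasing, with union $\Kb$.
\item[\rm(3)] The field $\Kfl$ contains every finite extension whose
different has valuation at most $e/(p-1)$. For odd $p$, it fails to contain
an explicit extension whose different has valuation at most $13e+1$.
\end{enumerate}
\end{main}

In (2), the statement on the union is an immediate consequence of a theorem
of Emerton and Gee~\cite{EG}. Theorem~B also has a global form, of which we
record one consequence.

\begin{main}{D}
Let $F$ be a number field and $\mathfrak p$ a place of $F$ above $p$. The
field generated by all torsion points of all abelian varieties over $F$ with
semi-stable reduction at $\mathfrak p$ does not contain the field cut out by
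the $p$-adic representation of Ramanujan's form $\Delta$.
\end{main}

\noindent{\bf 1.3. The approach.}
Let $\rho$ be a semi-stable representation on a space $V$, and $T\subset V$
a stable lattice. The ramification bounds say that $\rho(G_K^u)$ is close to
the identity in $\GL(T)$. This gives no information on its structure when
$\dim V$ is unbounded, since a free pro-$p$ group embeds in a product of
congruence subgroups of any fixed level. The point is that the bounds hold
for {\em every} stable lattice. We apply them to the lattice of $\End(V)$
spanned by the logarithms of the elements of $\rho(G_K^u)$. It follows that
this lattice is a powerful Lie algebra, and that $\rho(G_K^u)$ is a uniform
group.

Like Sen, we then apply class field theory to abelian subquotients. To
remove the dependence on $\rho$, we argue by induction along a sequence of
indices which accumulates at the point where uniformity begins. Theorem~B
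comes from passing to the limit over all $\rho$ in the logarithms, and from
a theorem of Liu~\cite{Li}.

\bigskip
\noindent{\bf 1.4. Summary of contents.}
We first collect what is needed from ramification theory (\S\ref{sec:ram}).
Then we show that high ramification groups are uniform (\S\ref{sec:log}) and
deduce Theorem~A (\S\ref{sec:per}). Theorem~B is proved in \S\ref{sec:lie},
which does not depend on \S\ref{sec:per}. Theorems C and D are proved in
\S\ref{sec:app}.

\section{Ramification groups and lattices}\label{sec:ram}

This section contains two preliminary results: a consequence of class field
theory, and a ramification bound valid for all lattices of given weights.

We fix the following notations. The valuation $v$ on $\Kb$ is normalized by
$v(p)=e$, and $k$ is the residue field of $K$. We use the upper numbering of
\cite{Se1}. If $\Gamma$ is a quotient of $G_K$, then $\Gamma^u$ is the image
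of the closed normal subgroup $G_K^u$, which is a pro-$p$ group for $u>0$.
Representations are continuous, on finite-dimensional $\QQ_p$-vector spaces,
and the cyclotomic character has weight $1$. We write $K(V)$ for the field
cut out by $V$. A {\em lattice} is a finitely generated $\ZZ_p$-submodule,
{\em not necessarily of full rank}.

Every finite flat $\cO_K$-group scheme embeds in an abelian scheme, by a
theorem of Raynaud (\cite{BBM}, 3.1.1). The rational Tate modules of
$p$-divisible groups are exactly the crystalline representations with
weights in $\{0,1\}$, by work of Fontaine, Breuil and Kisin (see \cite{Ki},
Theorem~0.3). This gives the equality $\Kfl=\Kcr_1$.

From the main theorem of~\cite{Sen} we use only the following consequence,
which we call Sen's theorem: {\em if a quotient $\Gamma$ of $G_K$ is a
$p$-adic Lie group, then $\Gamma^u$ is open in the inertia group $\Gamma^0$
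for all $u\ge 0$}.

\subsection{Abelian ramification groups}

\begin{stat}{Lemma}\label{cft}
Let $\Gamma$ be a quotient of $G_K$ and $0\le s<t$. Assume that $\Gamma^s$
is abelian. Then:
\begin{enumerate}
\item[\rm(1)] $(\Gamma^t)^p\subset\Gamma^{t+\min(t-s,e)}$.
\item[\rm(2)] If $t-s>e$, then $(\Gamma^t)^p=\Gamma^{t+e}$.
\end{enumerate}
\end{stat}

\begin{proo}
All these subgroups are closed, so we may assume that $\Gamma$ is finite.
Let $A=\Gamma^s$, let $E$ be its fixed field, $e'$ the ramification index of
$E/K$ and $\psi=\psi_{E/K}$ the Herbrand function. For $x\ge s$ we have
$\Gamma^x=\Gamma^x\cap A=A^{\psi(x)}$. Since $\Gal(E/K)^s$ is trivial, we
also have $\psi(x)=\psi(s)+e'(x-s)$.

Let $U^i$ be the group of units of $E$ congruent to $1$ modulo the $i$-th
power of the maximal ideal. For $\tau>0$, the reciprocity map sends
$U^{\lceil\tau\rceil}$ onto $A^\tau$ (\cite{Se1}, XV, \S2). Moreover
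$(U^i)^p\subset U^{\min(pi,\,i+ee')}$, and $(U^i)^p=U^{i+ee'}$ if
$i>ee'/(p-1)$. Take $i=\lceil\psi(t)\rceil$, so that $i\ge e'(t-s)$. Then
$$
\min(pi,\,i+ee')\ \ge\ \psi(t)+e'\min(t-s,e)\ =\ \psi\big(t+\min(t-s,e)\big),
$$
which proves (1). If $t-s>e$ then $i>ee'$, and
$i+ee'=\lceil\psi(t+e)\rceil$. This proves (2).
\end{proo}

\subsection{Lattices in semi-stable representations}

\begin{stat}{Proposition}\label{bound}
For each $r\ge1$ there is a real number $b=b(K,r)>0$ such that $G_K^b$ acts
trivially on $\Lambda/p^4\Lambda$, for every stable lattice $\Lambda$ in a
semi-stable representation with weights in $[-r,r]$. If $p$ is odd one may
take $b=(6+\alpha)e$, with $\alpha$ as in Theorem~A.
\end{stat}

For odd $p$ this is a special case of the theorem of Caruso and Liu. In
order to include $p=2$ we add an argument valid for all $p$, whose first
step follows Fontaine's method.

\begin{proo}
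A stable lattice has full rank in the subrepresentation that it spans, which
is again semi-stable. By considering $\Lambda(r)$ and $\ZZ_p(r)$, we reduce
to weights in $[0,h]$ with $h=2r$.

For odd $p$, Theorem~1.1 of \cite{CL} implies the following statement, its
actual bound being sharper: if $\alpha\ge0$ is an integer with
$nh\le p^\alpha(p-1)$, then $G_K^u$ acts trivially on $\Lambda/p^n\Lambda$
for $u\ge(n+\alpha+2)e$. Taking $n=4$ gives the stated value of $b$. We now
treat an arbitrary $p$, in three steps.

\smallskip
\noindent(a) Let $K_\infty$ be obtained by adjoining to $K$ a compatible
system of $p^n$-th roots of a uniformizer, and let
$G_\infty=\Gal(\Kb/K_\infty)$. The theory of the field of norms identifies
$G_\infty$ with the absolute Galois group of $\cX=k((z))$. By Kisin's
results (\cite{Ki}, 1.3.15, 2.1.5 and 2.1.15), the restriction of $\Lambda$
to $G_\infty$ comes from a free Breuil-Kisin module of height at most $h$.
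Thus, with $a=eh$ and $d$ the rank of $\Lambda$, the $G_\infty$-module
$\Lambda/p\Lambda$ is the set of the $p^d$ row vectors $x$ over
$\cX^{\rm sep}$ such that
$$
x^{(p)}=xA .
$$
Here $x^{(p)}$ is obtained by raising the entries to the power $p$, and the
matrices $A$ and $z^aA^{-1}$ have entries in $k[[z]]$. Normalize the
valuation by $v(z)=1$. The solutions are integral. A nonzero solution
satisfies $v(x)\ge pv(x)-a$, that is, $v(x)\le a/(p-1)$.

Let $\cY$ be the field generated by the solutions, and fix an integer
$m>pa/(p-1)$. By Fontaine's criterion (\cite{Fo}, Proposition~1.5; see also
\cite{Yo}), the group $\Gal(\cY/\cX)^m$ is trivial if $\cY$ embeds in every
algebraic extension $E/\cX$ for which there is a morphism of
$\cO_\cX$-algebras $\eta:\cO_\cY\to\cO_E/z^m$. Given $\eta$ and a solution
$x$, lift $\eta(x)$ to a vector $\tilde x$ over $\cO_E$ and set
$\epsilon=\tilde x^{(p)}-\tilde xA$, so that $v(\epsilon)\ge m$. Since
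$m-a>a/(p-1)$, the map $\delta\mapsto(\delta^{(p)}+\epsilon)A^{-1}$ is a
contraction of the set of vectors of valuation at least $m-a$ over the
complete field $\cX(\tilde x)$. Its fixed point gives a solution
$\tilde x+\delta$ over $E$. Since $m>1$, the map $\eta$ preserves the
valuation of a uniformizer of $\cY$, hence all valuations smaller than $m$.
Therefore distinct solutions $x$ give distinct solutions over $E$. So $E$
contains all the solutions, and the criterion applies.

By \cite{Wi}, 3.3.6 we have $G_\infty\cap G_K^m=G_\cX^{\psi(m)}$, where
$\psi=\psi_{K_\infty/K}$. As $\psi(m)\ge m$, the group $G_\infty\cap G_K^m$
acts trivially on $\Lambda/p\Lambda$. So does the closed normal subgroup $N$
of $G_K$ that it generates. Note that $N\subset G_K^m$ and that $N$ does not
depend on $\Lambda$.

\smallskip
\noindent(b) We show that $N$ contains a ramification group. The group
$\cQ=\Gal(K_\infty(\mu_{p^\infty})/K)$ is open in
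$\ZZ_p\rtimes\ZZ_p^\times$, and $G_\infty$ is the preimage of
$H=\cQ\cap\ZZ_p^\times$. A closed normal subgroup of $\cQ$ with open image
in $\ZZ_p^\times$ is open, as one sees by taking commutators with
$\cQ\cap\ZZ_p$. This applies to the inertia group, so $\cQ^m$ is open by
Sen's theorem. It then applies to the image of $N$, which contains
$\cQ^m\cap H$. Hence this image contains $\cQ^{m'}$ for some $m'\ge m$.
Since $N$ also contains the kernel of $G_K^m\to\cQ$, we obtain
$G_K^{m'}\subset N$.

\smallskip
\noindent(c) Assume that $G_K^s$ acts trivially on $\Lambda/p^i\Lambda$ for
some $i\ge1$, and let $\Gamma$ be the image of $G_K$ in
$\GL(\Lambda/p^{i+1}\Lambda)$. Then $\Gamma^s$ is abelian and killed by $p$,
so $\Gamma^{s+3e}=1$ by Lemma~\ref{cft}(2) with $t=s+2e$. Thus we may take
$b=m'+9e$.
\end{proo}

\section{Logarithms of ramification groups}\label{sec:log}

In this section we draw the group-theoretic consequence of
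Proposition~\ref{bound}. We work with an arbitrary profinite group, so as to
cover number fields later on.

\subsection{Powerful lattices}

\begin{para}{Reminder}\label{lazard}
Let $T$ be a free $\ZZ_p$-module of finite rank. The series $\exp$ and
$\log$ define inverse homeomorphisms between $p^2\End(T)$ and
$1+p^2\End(T)$. We call a lattice $\Lambda\subset p^2\End(T)$ {\em powerful}
if $[\Lambda,\Lambda]\subset p^2\Lambda$. For $x,y\in\Lambda$, the
homogeneous terms of the Campbell-Hausdorff series then lie in $\Lambda$ and
tend to $0$. The following facts go back to Lazard~\cite{La}; see
\cite{DDMS}, \S4.3 and \S9.4.
\begin{enumerate}
\item[(a)] The set $\exp\Lambda$ is a uniform pro-$p$ group, and
$\exp(p^n\Lambda)$ is a normal subgroup of it.
\item[(b)] For $x,y\in\Lambda$, the elements $\exp x$ and $\exp y$ are
congruent modulo $\exp(p^n\Lambda)$ if and only if $x-y\in p^n\Lambda$.
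\item[(c)] The logarithm induces an isomorphism from the Frattini quotient
of $\exp\Lambda$ to the additive group $\Lambda/p\Lambda$.
\item[(d)] For $x,y\in\Lambda$ we have
$\log\big(\exp(p^nx)\exp(p^ny)\big)\in p^n(x+y)+p^{2n}\Lambda$.
\end{enumerate}
\end{para}

\subsection{Small normal subgroups}

Let $\Pi$ be a profinite group and $\rho:\Pi\to\GL(V)$ a representation. We
let $\Pi$ act on $\End(V)$ by conjugation.

\begin{para}{Definition}
A closed normal subgroup $N\subset\Pi$ is {\em small for $V$} if it acts
trivially on $\Lambda/p^4\Lambda$ for every $\Pi$-stable lattice $\Lambda$
of $V$ or of $\End(V)$.
\end{para}

In this case $\rho(N)\subset1+p^2\End(T)$, where $T\subset V$ is a stable
lattice of full rank, so the logarithm is defined and injective on
$\rho(N)$.

\begin{stat}{Proposition}\label{small}
Assume that $N$ is small for $V$. Then:
\begin{enumerate}
\item[\rm(1)] The set $\cL=\log\rho(N)$ is a $\Pi$-stable powerful lattice.
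In particular $\rho(N)$ is uniform.
\item[\rm(2)] Every $\Pi$-stable lattice $\Lambda\subset\cL$ is powerful,
and $\exp\Lambda$ is a closed normal subgroup of $\rho(\Pi)$.
\item[\rm(3)] If $\Lambda$ is as in {\rm(2)} and $g\in\rho(\Pi)$ acts
trivially on $\Lambda/p^n\Lambda$, then
$[g,\exp\Lambda]\subset\exp(p^n\Lambda)$.
\end{enumerate}
\end{stat}

\begin{proo}
Let $\cL'$ be the $\ZZ_p$-module spanned by $\cL$. It is a lattice, being
contained in $p^2\End(T)$, and it is $\Pi$-stable because $N$ is normal. Let
$\Lambda$ be any $\Pi$-stable lattice of $\End(V)$. For $g\in\rho(N)$ we
have
$$
\ad(\log g)=\log\Ad(g)=\sum_{m\ge1}\frac{(-1)^{m-1}}{m}\,(\Ad(g)-1)^m .
$$
Since $N$ is small, the $m$-th term maps $\Lambda$ into
$m^{-1}p^{4m}\Lambda\subset p^4\Lambda$. Hence
$[\cL',\Lambda]\subset p^4\Lambda$. In particular every stable lattice
contained in $\cL'$ is powerful, and so is $\cL'$ itself.

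Now $\rho(N)$ is a closed subgroup of the pro-$p$ group $\exp\cL'$. By
\ref{lazard}(c) and the definition of $\cL'$, it maps onto the Frattini
quotient. Therefore $\rho(N)=\exp\cL'$, that is, $\cL=\cL'$. This proves (1)
and the first part of (2). The remaining assertions follow from the formula
$g\exp(x)g^{-1}=\exp(\Ad(g)x)$ and from \ref{lazard}(a) and (b).
\end{proo}

If $V$ is a semi-stable representation of $G_K$ with weights in $[0,r]$,
then $V$ and $\End(V)$ are semi-stable with weights in $[-r,r]$. So
Proposition~\ref{bound} gives:

\begin{stat}{Corollary}\label{uniform}
Let $\rho:G_K\to\GL(V)$ be semi-stable with weights in $[0,r]$. For all
$u\ge b(K,r)$, the subgroup $G_K^u$ is small for $V$, and $\rho(G_K^u)$ is a
uniform pro-$p$ group.
\end{stat}

\section{Periodicity of the ramification filtration}\label{sec:per}

In this section we prove Theorem~A with $c=b+2e$, where $b=b(K,r)$. We fix a
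semi-stable representation with weights in $[0,r]$ and call $\cG$ its image.
For $x\ge0$ we set
$$
\cL_x=\log\cG^{b+x}.
$$
By \ref{small} and \ref{uniform}, this is a decreasing family of stable
powerful lattices.

\subsection{Multiplication by $p$ on the lattices}

\begin{stat}{Lemma}\label{approx}
Let $0\le y<x$. Then:
\begin{enumerate}
\item[\rm(1)] $p\cL_x\subset\cL_{x+\min(x-y,e)}+p^4\cL_y$.
\item[\rm(2)] If $x-y>e$, then $\cL_{x+e}\subset p\cL_x+p^4\cL_y$.
\end{enumerate}
\end{stat}

\begin{proo}
Let $\Gamma=\cG/\exp(p^4\cL_y)$. Since $\cG^{b+y}=\exp\cL_y$ acts trivially
on $\cL_y/p^4\cL_y$, the group $\Gamma^{b+y}$ is abelian by \ref{small}(3).
Lemma~\ref{cft} with $s=b+y$ and $t=b+x$ gives
$$
\exp(p\cL_x)\subset\exp(\cL_{x+\min(x-y,e)})\cdot\exp(p^4\cL_y),
$$
and also $\exp(\cL_{x+e})\subset\exp(p\cL_x)\cdot\exp(p^4\cL_y)$ if $x-y>e$.
For two stable lattices $\Lambda,\Lambda'\subset\cL_0$, the set
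$\exp(\Lambda+\Lambda')$ is a group by \ref{small}(2), so it contains
$\exp\Lambda\cdot\exp\Lambda'$. We conclude by taking logarithms.
\end{proo}

The error term $p^4\cL_y$ could a priori be much larger than $\cL_x$. The
next proposition removes it.

\begin{stat}{Proposition}\label{period}
For all $x\ge2e$ we have $\cL_{x+e}=p\cL_x$.
\end{stat}

\begin{proo}
The function $f(t)=t+\min(t/2,e)$ is an increasing bijection of the set of
positive real numbers. For $i\in\ZZ$, set
$$
x_i=f^i(x),\qquad d_i=x_{i+1}-x_i=\min(x_i/2,e),\qquad\Lambda_i=\cL_{x_i}.
$$
We have $x_i\le\frac32x_{i-1}$, hence $d_i\le\frac32d_{i-1}$, and therefore
\begin{equation}\label{gap}
x_i-x_{i-2}=d_{i-1}+d_{i-2}\ge\Big(\frac23+\frac49\Big)d_i>d_i .
\end{equation}
Since moreover $d_i\le e$, Lemma~\ref{approx}(1) gives
\begin{equation}\label{rec}
p\Lambda_i\subset\Lambda_{i+1}+p^4\Lambda_{i-2}\qquad\text{for all }i\in\ZZ.
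\end{equation}
We claim that $p\Lambda_i\subset\Lambda_{i+1}$ for all $i$. As $i$ tends to
$-\infty$, the lattices $\Lambda_i$ increase inside the noetherian module
$\cL_0$. So $\Lambda_i=\Lambda_{i+1}$ for $i\ll0$, and the claim holds for
these $i$. Assume that it holds for $i-2$ and $i-1$. Then
$p^2\Lambda_{i-2}\subset\Lambda_i$, and \eqref{rec} becomes
$p\Lambda_i\subset\Lambda_{i+1}+p^2\Lambda_i$. By Nakayama's lemma, the
image of $p\Lambda_i$ in $\Lambda_i/\Lambda_{i+1}$ is zero. The claim
follows by induction.

Since $x\ge2e$ we have $d_0=e$, so $\Lambda_0=\cL_x$ and
$\Lambda_1=\cL_{x+e}$. The claim gives $p\Lambda_0\subset\Lambda_1$.
Conversely $x_0-x_{-2}>e$ by \eqref{gap}, so Lemma~\ref{approx}(2) gives
$\Lambda_1\subset p\Lambda_0+p^4\Lambda_{-2}$. By the claim again,
$p^4\Lambda_{-2}\subset p^2\Lambda_0$. Hence $\Lambda_1=p\Lambda_0$.
\end{proo}

\subsection{The uniform form of Sen's theorem}

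\begin{para}{Proof of Theorem A}
We first treat the group $\cG$. Assertion (1) is Proposition~\ref{period}.
For (2), let $n$ be the integer part of $(u-c)/e$ and let $g\in\cG^u$. Then
$g\in\cG^{c+ne}$, so by (1) we have $g=g_0^{p^n}$ for some $g_0\in\cG^c$.
Set $\Lambda=\log\cG^w$. Since $g_0$ acts trivially on
$\Lambda/p^4\Lambda$, the element $g$ acts trivially on
$\Lambda/p^{n+4}\Lambda$. Using \ref{small}(3) and (1), we get
$$
[g,\cG^w]\subset\exp(p^{n+4}\Lambda)=\cG^{w+(n+4)e}\subset\cG^{u+w-c+3e}.
$$
Both assertions pass to quotients. The class of representations considered
is stable under direct sums, so every finite Galois extension contained in
$\Kst_r$ lies in a single field $K(V)$. This proves the theorem when $L/K$
is finite. The general case follows by compactness.\hfill$\square$
\end{para}

\begin{para}{Remark}
It follows that $(\cG^u:\cG^{u+e})=p^d$ for all $u\ge c$, where $d$ is the
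dimension of $\cG^u$. By Sen's theorem, $d$ is the dimension of the inertia
group. Thus this dimension, and all the ramification breaks beyond $c$, can
be read on the quotient $\cG/\cG^{c+e}$.
\end{para}

\section{$p$-adic Lie extensions}\label{sec:lie}

In this section we prove Theorem~B together with its global form. We use the
following theorem of Liu, which was conjectured by Fontaine.

\subsection{Limits of torsion representations}

\begin{stat}{Theorem}\label{liu}
Let $\Lambda$ be a free $\ZZ_p$-module of finite rank with a continuous
action of $G_K$. Assume that for every $n$, the module $\Lambda/p^n\Lambda$
is the quotient of two stable lattices in a semi-stable (resp.\ crystalline)
representation with weights in $[-r,r]$. Then $\Lambda[1/p]$ is semi-stable
(resp.\ crystalline) with weights in $[-r,r]$.
\end{stat}

\begin{proo}
This is the main theorem of \cite{Li}, applied to $\Lambda(r)$.
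\end{proo}

\subsection{The adjoint representation}

Let $\Pi$ be a profinite group with a continuous homomorphism $G_K\to\Pi$.
Let $(\rho_i,V_i)_{i\in I}$ be a family of representations of $\Pi$ whose
restrictions to $G_K$ are semi-stable (resp.\ crystalline) with weights in
$[0,r]$. We denote by $N$ the closed normal subgroup of $\Pi$ generated by
the image of $G_K^b$, where $b=b(K,r)$, and we set
$N_0=N\cap\bigcap_i\ker\rho_i$.

\begin{stat}{Theorem}\label{adjoint}
Let $\sigma:\Pi\to\GL(W)$ be a representation which is trivial on $N_0$, and
let $\nn$ be the Lie algebra of $\sigma(N)$. Then $\nn$ is a semi-stable
(resp.\ crystalline) representation of $G_K$ with weights in $[-r,r]$.
\end{stat}

\begin{proo}
For a finite subset $J\subset I$, let $(\rho_J,V_J)$ be the direct sum of
the $(\rho_i,V_i)$ for $i\in J$. If $\Lambda$ is a $\Pi$-stable lattice of
$V_J$ or of $\End(V_J)$, then the kernel of the action of $\Pi$ on
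$\Lambda/p^4\Lambda$ is closed, normal, and contains the image of $G_K^b$.
So $N$ is small for $V_J$, and $\cL_J=\log\rho_J(N)$ is a stable powerful
lattice by \ref{small}(1). For $J\subset J'$, restriction to $V_J$ gives a
surjective linear map $\cL_{J'}\to\cL_J$. The limit
$\cL=\varprojlim\cL_J$ is a compact $\ZZ_p$-module, and the exponentials
define a $\Pi$-equivariant homeomorphism
$$
\exp:\cL\longrightarrow\varprojlim\rho_J(N)=N/N_0 .
$$
In particular $\sigma(N)$ is a pro-$p$ group. The formula
$\log g=p^{-n}\log(g^{p^n})$, for $n$ large, defines a continuous map from
$\sigma(N)$ to $\nn$ whose image spans $\nn$. We consider the continuous
equivariant map
$$
\ell:\cL\longrightarrow\nn,\qquad\ell(x)=\log\sigma(\exp x).
$$
Let us show that $\ell$ is additive. Let $x,y\in\cL$. By \ref{lazard}(d),
applied in each $\cL_J$, there are elements $z_n\in\cL$ tending to $x+y$
such that $(\exp x)^{p^n}(\exp y)^{p^n}=(\exp z_n)^{p^n}$. For large $n$ we
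get
$$
\ell(z_n)=p^{-n}\log\big(\exp(p^n\ell(x))\exp(p^n\ell(y))\big).
$$
The left side tends to $\ell(x+y)$ and the right side tends to
$\ell(x)+\ell(y)$. So $\ell$ is additive, and $\ZZ_p$-linear by continuity.

The image $\Lambda=\ell(\cL)$ is compact, hence it is a stable lattice of
full rank in $\nn$. For each $n$, the kernel of $\cL\to\Lambda/p^n\Lambda$
is open. By compactness it contains the kernel of $\cL\to\cL_J$ for some
$J$. Thus $\Lambda/p^n\Lambda$ is a quotient of the stable lattice
$\cL_J\subset\End(V_J)$. Since $\End(V_J)$ is semi-stable (resp.\
crystalline) with weights in $[-r,r]$, we conclude by Theorem~\ref{liu}.
\end{proo}

\begin{para}{Proof of Theorem B}
Take $\Pi=G_K$, so that $N=G_K^b$, and let the $V_i$ run through the
isomorphism classes of the representations which define $\Kst_r$ (resp.\
$\Kcr_r$). The compact $p$-adic Lie group $\Gal(M/K)$ has a faithful
representation $\sigma$ (\cite{DDMS}, Chapters 7 and 8). By the hypothesis
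on $M$, it is trivial on $N_0$. By Sen's theorem $\nn=\ii$, and
Theorem~\ref{adjoint} applies.\hfill$\square$
\end{para}

\section{Applications}\label{sec:app}

We now come back to the field $\Kfl$. The three parts of Theorem~C are
proved in turn, and Theorem~D after them.

\subsection{Infinite extensions}

\begin{para}{Proof of Theorem C(1)}
Assume that $L/K$ is unramified. The field $L^{\rm ab}$ is generated by
unramified extensions and by the torsion points of a Lubin-Tate group over
$\cO_L$. The former are obtained from \'etale group schemes. The latter lie
in $\Kfl$ because Weil restriction along the finite \'etale map
$\cO_K\to\cO_L$ preserves finite flat group schemes.

Conversely, assume that $L^{\rm ab}\subset\Kst_r$. Let $M$ be the compositum
of the $\ZZ_p$-extensions of $L$. It is a $p$-adic Lie extension of $K$. By
class field theory, its inertia Lie algebra is the Lie algebra of
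$\cO_L^\times$, that is, $L$ with its natural action of $\Gal(L/K)$. By
Theorem~B this representation is semi-stable. A semi-stable representation
with finite image is unramified, so $L/K$ is unramified.\hfill$\square$
\end{para}

\begin{para}{Proof of Theorem C(2)}
Let $r\ge1$. The space $H^1(G_K,\QQ_p(r+1))$ is nonzero and all its classes
are crystalline (\cite{BK}, Example~3.9). Choose a non-split extension
$$
0\longrightarrow\QQ_p(r+1)\longrightarrow W\longrightarrow\QQ_p\longrightarrow0 .
$$
Then $K(W)\subset\Kcr_{r+1}$. Let $U$ be the subgroup of unipotent elements
in the image of $G_K$. It is nontrivial, for otherwise the image would be
abelian and the extension would split. The inertia group acts on $U$ through
a nontrivial character. Being normal, it contains its commutators with $U$,
which fill an open subgroup of $U$. So the inertia Lie algebra contains
$\QQ_p(r+1)$, and $K(W)\not\subset\Kst_r$ by Theorem~B. Hence both sequences
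are strictly increasing.

By \cite{EG}, Theorem~1.2.2, every continuous homomorphism
$G_K\to\GL_d(\overline{\mathbb F}_p)$ has a crystalline lift. Apply this to
the regular representation modulo $p$ of a finite Galois group $\Gal(L/K)$.
After a Tate twist, the weights of the lift lie in some interval $[0,r]$.
Since $K(\mu_{p^\infty})\subset\Kcr_1$, we obtain
$L\subset\Kcr_r$.\hfill$\square$
\end{para}

\begin{para}{Remark}\label{converse}
Theorem~B has a partial converse: if $\ii$ is semi-stable and has trivial
centre, then $M\subset\Kst_r$ for some $r$. Indeed, the inertia group then
acts on $\ii$ with finite kernel. So $M$ lies in the compositum of $K(\ii)$,
of the maximal unramified extension, and of a finite extension of $K$. Each
of these three fields lies in some $\Kst_r$.
\end{para}

\subsection{Finite extensions}

The next two propositions prove Theorem~C(3). The first one is elementary.
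As for the Kummer group schemes of \cite{MRT}, the group scheme is obtained
as a closure inside a smooth model of a torus.

\begin{stat}{Proposition}
Let $L/K$ be a finite extension whose different $\mathfrak D$ satisfies
$v(\mathfrak D)\le e/(p-1)$. Then $L\subset K(G(\Kb))$ for some finite flat
group scheme $G$ killed by $p$.
\end{stat}

\begin{proo}
Write $\cO_L=\cO_K[X]/(f)$ and let $S$ be the set of roots of $f$ in $\Kb$.
Evaluation embeds the ring $B=\cO_L\otimes_{\cO_K}\cO_{\Kb}$ in
$(\cO_{\Kb})^S$. The element $f(X)/(X-s)$ takes the value $f'(s)$ at $s$ and
vanishes at the other roots. Hence $B$ contains every vector whose entries
have valuation at least $v(\mathfrak D)$. For $\zeta\in\mu_p(\Kb)^S$, the
vector $\zeta-1$ is of this kind, so $\zeta\in B^\times$.

Let $\mathcal U$ be the Weil restriction of $\mathbb G_m$ from $\cO_L$ to
$\cO_K$. We have shown that all the $p$-torsion points of $\mathcal U(\Kb)$
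are integral. Their scheme-theoretic closure $G$ in the affine group scheme
$\mathcal U$ is therefore finite and flat. An element of $G_K$ which fixes
$G(\Kb)=\mu_p(\Kb)^S$ pointwise fixes every element of $S$.
\end{proo}

\begin{stat}{Proposition}
Assume that $p$ is odd. Let $L/K$ be a Lubin-Tate extension with group
$\cO_K^\times/(1+\pi^{10e+1}\cO_K)$, where $\pi$ is a uniformizer. Let $M$
be the maximal abelian extension of $L$ of exponent $p$. Then
$M\not\subset\Kst_1$, and the different of $M/K$ has valuation at most
$13e+1$.
\end{stat}

\begin{proo}
Let $\Gamma=\Gal(M/K)$ and $A=\Gal(M/L)\simeq L^\times/L^{\times p}$. The
last break of $L/K$ is $w=10e$. For $s>w$ the group $\Gamma^s$ lies in $A$,
so it is abelian and killed by $p$. Lemma~\ref{cft}(2) with $s=w+e/2$ and
$t=w+2e$ gives $\Gamma^{13e}=1$. The valuation of the different is
$\int_{-1}^\infty(1-|\Gamma^u|^{-1})\,du$, which is then at most $13e+1$.

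Suppose that $M\subset\Kst_1$. Choose $\tau\in\Gal(L/K)^w$ of order $p$ and
lift it to $\tilde\tau\in\Gamma^w$. For $a\in A$ we have
$[\tilde\tau,a]\in\Gamma^w$ since $\Gamma^w$ is normal. By Theorem~A(2) with
$c=10e$, we get
$$
[\tilde\tau,[\tilde\tau,a]]\in\Gamma^{13e}=1 .
$$
So $(\tau-1)^2$ kills $L^\times/L^{\times p}$. As $p\ge3$, so does
$(\tau-1)^{p-1}=1+\tau+\dots+\tau^{p-1}$. In other words, if $E$ is the
field fixed by $\tau$, then every norm from $L$ to $E$ is a $p$-th power in
$L$.

This is impossible. Since $E\ne\QQ_p$, the group $E^\times/E^{\times p}$ has
order at least $p^3$. The norms form a subgroup of index $p$ in it, whereas
the kernel of its map to $L^\times/L^{\times p}$ has order at most $p$.
\end{proo}

\subsection{Abelian varieties over number fields}

\begin{para}{Proof of Theorem D}
Let $K=F_{\mathfrak p}$ and $\Pi=\Gal(\overline F/F)$, with $G_K\to\Pi$ the
inclusion of a decomposition group. Let the $V_i$ be the rational $p$-adic
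Tate modules of the abelian varieties in the statement. Their restrictions
to $G_K$ are semi-stable with weights in $\{0,1\}$ (see~\cite{CI}). Define
$N$ and $N_0$ as before Theorem~\ref{adjoint}. For a prime $l\ne p$, the
inertia group acts unipotently on the $l$-adic Tate modules, so the pro-$p$
group $G_K^b$ acts trivially on them, and so does $N$. Therefore $N_0$ fixes
all the torsion points under consideration.

Let $\sigma:\Pi\to\GL_2(\ZZ_p)$ be the restriction of the representation
attached to $\Delta$. Its image is open \cite{Se2}, and its two Hodge-Tate
weights differ by $11$ \cite{Fa}. If the theorem were false, $\sigma$ would
be trivial on $N_0$. The Lie algebra $\nn$ of $\sigma(N)$ is an ideal of
$\mathfrak{gl}_2$. By Sen's theorem it contains the Lie algebra of the
inertia group at $\mathfrak p$. The latter does not consist of scalars,
because the two weights are distinct. So $\nn$ contains $\mathfrak{sl}_2$,
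whose weights are $-11,0,11$. This contradicts Theorem~\ref{adjoint} with
$r=1$.\hfill$\square$
\end{para}

\subsection{Conclusion}

We have not tried to optimize the constant of Theorem~A. For fixed $p$ it
must grow linearly with $e$, since assertion (1) fails for $K^{\rm ab}/K$
when $u$ is a positive integer smaller than $e/(p-1)$. For $p=2$ we have
proved only that it exists.

Theorems A and B give necessary conditions for an extension to lie in
$\Kfl$, and we do not have a complete description of this field. In
particular Remark~\ref{converse} gives no control on $r$. Our arguments do
not cover non-commutative group schemes, and they have no bearing on the
conjecture of \cite{MRT} about Kummer group schemes.

\end{document}
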